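\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Div}{div}
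\DeclareMathOperator{\err}{err}
\newcommand{\fg}{\pi_1^{\textnormal{\'et}}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\bB}{\mathbf B}

\begin{document}
\title[The Jordan property for $F$-regular singularities]{The Jordan property for fundamental groups of $F$-regular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local \'etale fundamental group of a $d$-dimensional strongly $F$-regular singularity in characteristic $p$ has a normal abelian subgroup with at most $d$ generators, whose index is bounded in terms of $d$ and $p$ alone. This is the analog of a theorem of Braun--Filipazzi--Moraga--Svaldi on complex KLT singularities. It follows from a fixed point theorem: a finite group of order prime to $p$ acting on a strongly $F$-regular singularity lies, up to bounded index, in the inertia group of a valuation. The proof builds an equivariant arc by means of Frobenius, and needs no resolution of singularities, minimal model program or boundedness of Fano varieties. We also obtain a version of Abhyankar's lemma for $F$-pure pairs, and a uniform bound on the fundamental groups of birational models of strongly $F$-regular singularities.
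\end{abstract}

\maketitle

\section{Introduction}

The local fundamental group of a complex KLT singularity is finite. This was conjectured by Koll\'ar, proved for the \'etale group by Xu \cite{Xu14}, and proved in general by Braun \cite{Bra21}. In characteristic $p>0$, Carvajal-Rojas, Schwede and Tucker \cite{CRST18} showed that the local \'etale fundamental group of a strongly $F$-regular singularity $R$ has order prime to $p$ and at most $1/s(R)$, where $s(R)$ is the $F$-signature. Their question on the uniform positivity of $s(R)$ under reduction modulo $p$ has recently been answered in \cite{AA26,LP26}.

It remains to say which finite groups occur. The $F$-signature is arbitrarily small already for rational double points, so the bound $1/s(R)$ puts no restriction on the groups that appear in a given dimension. For quotient singularities, Jordan's theorem says that the group is abelian up to an index that depends only on the dimension. Braun, Filipazzi, Moraga and Svaldi \cite{BFMS22} proved the same for all complex KLT singularities. Their argument uses the minimal model program to extract a log Fano divisor, and then the method of Prokhorov--Shramov \cite{PS16} together with Birkar's boundedness of Fano varieties \cite{Bir21}. We prove the corresponding statement in every dimension and every positive characteristic, by a different route.

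\begin{theoremA}[Theorem \ref{thm.Jordan}]
For each $d$ and each prime $p$ there is a number $J=J(d,p)$ with the following property. Let $R$ be an $F$-finite, strictly Henselian, strongly $F$-regular local ring of dimension $d\geq 2$ and characteristic $p$, and let $Z\subseteq\Spec R$ be closed of codimension $\geq 2$. Then $\fg(\Spec R\setminus Z)$ has a normal abelian subgroup of index at most $J$ which is generated by at most $d$ elements.
\end{theoremA}

We do not assume that $R$ is $\mathbb Q$-Gorenstein or of finite type over a field, and $J$ does not depend on the $F$-signature, multiplicity or embedding dimension of $R$. In dimension two, a strongly $F$-regular singularity over an algebraically closed field is a linearly reductive quotient singularity \cite{LMM21}, so there the statement comes down to Jordan's theorem.

Theorem A is a consequence of the following result about group actions.

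\begin{theoremB}[Theorem \ref{thm.Inertia}]
Let $S$ be an $F$-finite strongly $F$-regular local ring of dimension $d$ and characteristic $p$. Let $G$ be a finite group of automorphisms of $S$, of order prime to $p$, acting trivially on the residue field. Then $G$ has a normal subgroup $A$ of index at most $J(d,p)$ which lies in the inertia group of a valuation ring of $K(S)$ dominating $S$. The group $A$ is abelian and generated by at most $d$ elements.
\end{theoremB}

In particular, $A$ has a fixed point on every equivariant proper birational model of $\Spec S$. For groups of prime power order acting on projective varieties, fixed point theorems of this kind can be obtained from $\chi(\mathcal O)$; see \cite{Hau19,KZ24}. We have no control over the Euler characteristics of the exceptional fibers over $\Spec S$, and we do not use them.

Because the index in Theorem B is uniform, the theorem also describes infinite fundamental groups. Abhyankar's lemma says that the tame fundamental group of the complement of a normal crossings divisor in a regular germ is abelian. Carvajal-Rojas and St\"abler \cite{CRS23} studied the analogous group for purely $F$-regular pairs, where the divisor is prime. We can treat every $F$-pure reduced boundary.

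\begin{theoremC}[Theorem \ref{thm.Abhyankar}]
Let $R$ be as in Theorem A, with algebraically closed residue field, and let $D$ be a reduced divisor such that $(R,D)$ is $F$-pure. Then the fundamental group classifying covers that are, in codimension one, tame along $D$ and \'etale elsewhere has an open normal abelian subgroup of index at most $J(d,p)$, topologically generated by at most $d$ elements.
\end{theoremC}

Koll\'ar and Takayama \cite{Kol93,Tak03} proved that a resolution of a complex KLT germ is simply connected. We obtain this up to a bounded error.

\begin{theoremD}[Corollary \ref{cor.Models}]
Let $R$ be as in Theorem A, and let $Y\to\Spec R$ be proper and birational with $Y$ normal. Then $\fg(Y)$ has order at most $J(d,p)$.
\end{theoremD}

In two respects these results are weaker than one might hope: our constant depends on $p$, and the proof does not make it explicit.

Here is the idea of the proof of Theorem B. We pass to the algebra $B=\bigoplus_{j\in\mathbb Z}S(jK_S)$, on which the Cartier operator gives a $G$-equivariant $p^{-1}$-linear map $\Phi$. We want to embed $B$ in a discrete valuation ring $O$ whose residue field has an inertial valuation, equivariantly for a subgroup of bounded index. The embedding is built as a limit of jets $B\to O/\tau^r$, using two operations. The first uses the pairing $\Phi^e(fg)$, whose rank is at most $p^{e(d+1)}$ however singular $S$ is, to move a jet off a given hypersurface. This costs a bounded index. The second is a Frobenius version of Hensel's lemma. It increases the precision of a jet at no cost, as long as certain functions behave along the jet like a $p$-basis. If the second operation ever fails, then the supposed $p$-basis can be made longer, and this can happen at most $d+1$ times.

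Several ingredients are borrowed. Lemma \ref{lem.BS} is the tight closure proof of the Brian\c con--Skoda theorem due to Hochster and Huneke \cite{HH90}. The ideals $\fa_e$ and $\fp(\gamma)$ below are versions along a jet of the splitting ideals and the splitting prime of Aberbach and Enescu \cite{AE05}. The use of an ultraproduct to take a limit of singularities follows de Fernex and Musta\c t\u a \cite{dFM09}.

\section{Preliminaries}

\begin{convention}
All rings have characteristic $p>0$, and $q$ always stands for $p^e$. The local rings called $R$ and $S$ are Noetherian and $F$-finite. We write $K(-)$ for the fraction field. An additive map $\varphi$ from a ring to itself is \emph{$p^{-e}$-linear} if $\varphi(a^qb)=a\varphi(b)$.

Let a finite group $H$ of order prime to $p$ act linearly on a vector space over an algebraically closed field $k$. A vector $f$ is \emph{semi-invariant} if $hf=\chi(h)f$ for a character $\chi\colon H\to k^\times$. By averaging, semi-invariants lift along equivariant surjections to semi-invariants with the same character.
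\end{convention}

\subsection{Strong $F$-regularity}
A local domain $S$ is \emph{strongly $F$-regular} if for every $0\neq c\in S$ and all $e\gg0$ some $p^{-e}$-linear map $S\to S$ sends $c$ to $1$. Such a ring is normal. The condition is equivalent to $s(S)>0$ by \cite{AL03}. The $F$-signature is unchanged by a flat local extension with regular closed fiber \cite[Theorem 5.6]{Yao06}, so strong $F$-regularity ascends along such extensions.

Until Section \ref{sec.Main} we work in the following situation.

\begin{setting}\label{set.Main}
The field $k$ is algebraically closed, $(S,\fn)$ is a complete strongly $F$-regular local ring of dimension $d\geq1$ with coefficient field $k$, and $G$ is a finite group of $k$-automorphisms of $S$ of order prime to $p$. We put $K=K(S)$ and $N=d+2$.
\end{setting}

\subsection{The canonical algebra}
We have $[K:K^p]=p^d$. The module $\Omega_S=\Omega_{S/\mathbb F_p}$ is finitely generated, and it is locally free of rank $d$ on the regular locus $U$ of $\Spec S$. Put
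\[
B=\bigoplus_{j\in\mathbb Z}B_j,\qquad B_j=\Gamma\bigl(U,(\Omega_S^d)^{\otimes j}\bigr).
\]
This is a graded domain with $B_0=S$, and $G$ acts on it. We will not need $B$ to be Noetherian. A generator $\theta$ of $\Omega^d_K$ identifies $B$ with $\bigoplus_j S(jK_S)\theta^j\subseteq K[\theta^{\pm1}]$, where $K_S=\Div\theta$.

Let $C\colon\Omega_K^d\to\Omega^d_K$ be the Cartier operator. Define an additive map $\Phi$ on $K[\theta^{\pm1}]$ by
\[
\Phi(a\theta^{1+pj})=C(a\theta)\,\theta^j\qquad(a\in K,\ j\in\mathbb Z),
\]
and by zero in degrees not congruent to $1$ modulo $p$. Since $C$ is $p^{-1}$-linear, $\Phi$ is $p^{-1}$-linear and independent of $\theta$. In particular, $\Phi$ commutes with $G$. Taking $\theta$ to be a local generator of $\Omega_S^d$ on $U$ shows that $\Phi(B)\subseteq B$.

\begin{lemma}\label{lem.Phi}
The map $\Phi\colon B\to B$ has the following properties.
\begin{enumerate}
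\item If $0\neq c\in B$, then $1\in\Phi^e(cB)$ for $e\gg0$.
\item There is a $G$-invariant $g\in B$ with $\Phi(g)=1$. For every ideal $I$ of $B$, the set $\Phi(I)$ is an ideal containing $I$.
\item Every matrix of the form $\bigl(\Phi^e(f_ig_j)\bigr)_{i,j}$ with $f_i,g_j\in B$ has rank at most $q^{d+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By duality for Frobenius on $U$ and reflexivity, every $p^{-e}$-linear map $S\to S$ has the form $f\mapsto\Phi^e(hf)$ with $h\in B_{1-q}$; compare \cite[Section 1.3]{BK05}. After multiplying $c$ by a homogeneous element, we may assume that its degree zero part $c_0$ is nonzero. For $e\gg0$ choose $h\in B_{1-q}$ with $\Phi^e(hc_0)=1$. When $q$ is large, the other components of $hc$ have degree not congruent to $1$ modulo $q$, so $\Phi^e$ kills them. This proves (1).

By (1), $\Phi(g)=1$ for some $g$, and we may average $g$ over $G$. The rest of (2) follows from $a\Phi(f)=\Phi(a^pf)$ and $f=\Phi(gf^p)$.

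The field $K(B)=K(\theta)$ has degree $q^{d+1}$ over its subfield of $q$-th powers. So any $q^{d+1}+1$ of the $f_i$ satisfy a nontrivial relation $\sum a_i^qf_i=0$ with $a_i\in B$. This gives a relation among the corresponding rows, proving (3).
\end{proof}

The next lemma produces valuations with a loss that depends only on the dimension.

\begin{lemma}\label{lem.BS}
Let $O\supseteq k$ be a complete discrete valuation ring with uniformizer $\tau$, whose residue field is finitely generated over $k$. Let $\fc\subseteq B\otimes_kO$ be an ideal containing a power of $\fn$ and a power of $\tau$, and let $z$ be an element with $z^N\notin\fc$. Then there are a valuation ring $(V,\fm_V)$ dominating $O$ and an $O$-algebra map $B\otimes_kO\to V$ such that $z\neq 0$ in $V$ and $\fc V\subseteq z\fm_V$.
\end{lemma}
\begin{proof}
Write $S=k[[y]]/I$ for a finite set of variables $y$, and put $S_O=O[[y]]/IO[[y]]$. This ring is $F$-finite of dimension $d+1$, and it is flat over $S$ with closed fiber $O$. Hence it is strongly $F$-regular. Let
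\[
T=B\otimes_SS_O=\bigoplus_jS_O(jD)\theta^j,
\]
where $D$ is the pullback of $K_S$. This is a domain. The map $B\otimes_kO\to T$ is an isomorphism modulo each power of $\fn$, so $z^N\notin\fc T$.

A $p^{-e}$-linear map $\varphi$ on $S_O$ extends to $T$ by $a\theta^{qj}\mapsto\varphi(a)\theta^j$, and by zero in degrees not divisible by $q$. As in the proof of Lemma \ref{lem.Phi}(1), it follows that for every $0\ne c\in T$ some $p^{-e}$-linear map $T\to T$ sends $c$ to $1$.

Suppose that $z$ is integral over $\fc T$. Then $z$ is integral over $\fc T\cap T_0$ in some finitely generated $S_O$-subalgebra $T_0\subseteq T$, and $\dim T_0\leq d+2=N$. Let $P$ be a prime of $T$. The localization of $T_0$ at $P\cap T_0$ has infinite residue field, so there $\fc T\cap T_0$ has a reduction $(g_1,\dots,g_N)$. Thus there is $c\neq0$ in $T_0$ with $cz^n\in(g_1,\dots,g_N)^nT_P$ for all $n$. In particular,
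\[
cz^{Nq}\in(g_1^q,\dots,g_N^q)T_P\quad\text{for all }q.
\]
Applying a $p^{-e}$-linear map that sends $c$ to $1$ gives $z^N\in\fc T_P$. As $P$ was arbitrary, this is a contradiction.

By the valuative criterion for integral dependence, there is a valuation ring $V\supseteq T$ with $z\notin\fc V$. Then $z\neq0$ and $\fc V\subseteq z\fm_V$. Since $\fc$ contains a power of $\tau$, the ring $V$ dominates $O$.
\end{proof}

\subsection{Notes on valuations}
Let $H\subseteq G$ act $k$-linearly on a field $L\supseteq k$. We call a valuation of $L$ \emph{inertial} for $H$ if its valuation ring is $H$-stable, contains $k$, and has residue field $k$.

\begin{lemma}\label{lem.TameInertia}
If $L$ has an inertial valuation with value group $\Gamma$, then the image of $H$ in $\operatorname{Aut}(L)$ embeds in $\Hom(\Gamma,k^\times)$. In particular, this image is abelian and is generated by at most $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)$ elements.
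\end{lemma}
\begin{proof}
The finite group $H$ acts trivially on the ordered group $\Gamma$. Send $h$ to the character that takes the value of $f$ to the residue of $hf/f$. If $h$ acts nontrivially on $L$, it has an eigenvector with eigenvalue different from $1$, so this character is nontrivial. For the last assertion, note that $\dim_{\mathbb F_\ell}\Gamma/\ell\Gamma\leq\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)$ for every prime $\ell$.
\end{proof}

\begin{definition}\label{def.Admissible}
Let $H\subseteq G$. An \emph{admissible $H$-ring} is a complete discrete valuation ring $O\supseteq k$ with a $k$-linear action of $H$, whose residue field $\kappa$ is finitely generated over $k$, such that
\begin{enumerate}
\item an element of $H$ that acts trivially on $\kappa$ acts trivially on $O$, and
\item $\kappa$ has an inertial valuation for $H$.
\end{enumerate}
\end{definition}

The action need not be faithful. By Lemma \ref{lem.TameInertia}, $H$ acts on $O$ through an abelian quotient. By (1), the extension $O^H\subseteq O$ is finite \'etale and Galois, so $O$ has an $H$-invariant uniformizer. We always denote one by $\tau$.

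Given characters $\chi_1,\dots,\chi_n$ of $H$, the associated \emph{Gauss extension} of $O$ is the completion of $O[z_1,\dots,z_n]_{(\tau)}$, with $hz_i=\chi_i(h)z_i$. It is again admissible. Indeed, an inertial valuation $w$ of $\kappa$ extends to one of $\kappa(z)$, by giving $\sum a_\alpha z^\alpha$ the lexicographic minimum of the pairs $(\alpha,w(a_\alpha))$ with $a_\alpha\neq0$.

We will use two standard facts about valued fields \cite{Rob56}. Any two extensions of a valued field embed in a common one. An existential statement with parameters in a nontrivially valued field, if true in some valued extension, is true in the algebraic closure.

\begin{lemma}\label{lem.BoundedDegree}
For every $n$ there is a number $D(n)$ with the following property. Let $O$ be a complete discrete valuation ring with uniformizer $\tau$, let $\cA$ be an $O$-algebra generated by $n$ elements as a module, let $\beta\in\cA$, and let $s\geq1$. Suppose that for some valuation ring $V$ dominating $O$ there is an $O$-algebra map $\cA\to V/\tau^sV$ that does not kill $\beta$. Then there is such a map with $V$ the integral closure of $O$ in a field extension of degree at most $D(n)$.
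\end{lemma}
\begin{proof}
Present $\cA$ as a module with $n$ generators and $n$ relations, and write down the multiplication table and the coordinates of $1$ and $\beta$. A map as in the statement is a point of $V^n$ satisfying $n^2+n+1$ congruences of degree at most two modulo $\tau^s$, and one non-congruence. Its existence is an existential statement about valued fields, whose shape depends only on $n$ and whose parameters lie in $K(O)$.

If there is no $D(n)$, choose a counterexample for each candidate bound and let $L$ be a nonprincipal ultraproduct of the fields $K(O)$. It is Henselian and nontrivially valued, and the statement holds in the ultraproduct of the fields $K(V)$. Hence it holds in a finite extension $L'$ of $L$. Now $L'$ is an ultraproduct of extensions of degree $[L':L]$. Since $L$ is Henselian, the valuation of $L'$ is the ultraproduct of their valuations. So the statement holds in almost all of these extensions, a contradiction.
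\end{proof}

\section{The Frobenius pairing along a jet has bounded rank}

\begin{definition}
Let $H\subseteq G$. An \emph{$H$-jet of precision $r\geq1$} is an $H$-equivariant $k$-algebra map
\[
\gamma\colon B\to O/\tau^r
\]
with $\gamma(\fn)\subseteq(\tau)$, where $O$ is an admissible $H$-ring. For an element or ideal $I$ of $B$, we write $v_\gamma(I)\in\{0,\dots,r\}$ for the largest $i\leq r$ such that $\gamma(I)\subseteq(\tau^i)$. Thus $v_\gamma(I)=r$ means that $\gamma(I)=0$.
\end{definition}

Fix an $H$-jet $\gamma$ and put $\bar r=\lceil r/N\rceil$. For $e\geq0$ define the $H$-stable ideal
\[
\fa_e=\fa_e(\gamma)=\bigl\{f\in B\bigm| v_\gamma\bigl(\Phi^e(fB)\bigr)\geq\bar r\bigr\}.
\]
By Lemma \ref{lem.Phi}(2),
\begin{equation}\label{eq.ae}
\fa_{e+1}\subseteq\Phi(\fa_{e+1})\subseteq\fa_e.
\end{equation}
The $q$-th power of an element of $O/\tau^{\bar r}$ is well defined in $O/\tau^{q\bar r}$. So we have an $O$-linear, $H$-equivariant map
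\[
\lambda_e\colon B\otimes_kO\to O/\tau^{q\bar r},\qquad f\otimes a\mapsto\gamma\bigl(\Phi^e(f)\bigr)^qa.
\]
Let $\fc_e$ be the largest ideal contained in the kernel of $\lambda_e$, and put
\[
\cA_e=(B\otimes_kO)/\fc_e.
\]
The ideal $\fc_e$ is $H$-stable. It contains $\tau^{q\bar r}$ and $(\fn^r)^{[q]}$, and its contraction to $B$ is $\fa_e$.

\begin{proposition}\label{prop.Rank}
The $O$-module $\cA_e$ is generated by at most $q^{d+1}$ elements.
\end{proposition}
\begin{proof}
Take finitely many $f_i\in B$. Since $O/\tau^{q\bar r}$ is Artinian, there are finitely many $g_j\in B$ such that the submodule of $\cA_e$ spanned by the $f_i$ is isomorphic to the row span of the matrix $\bigl(\lambda_e(f_ig_j)\bigr)$. Let $M$ be a matrix over $O$ that lifts $\bigl(\gamma(\Phi^e(f_ig_j))\bigr)$.

We claim that at most $q^{d+1}$ elementary divisors of $M$ have valuation less than $\bar r$. Let $\fb$ be the kernel of the $O$-algebra map $B\otimes_kO\to O/\tau^r$ induced by $\gamma$. Since $N(\bar r-1)<r$, Lemma \ref{lem.BS} applies to $\fb$ and $z=\tau^{\bar r-1}$. Over the resulting valuation ring $V$ we have
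\[
M\equiv\bigl(\Phi^e(f_ig_j)\bigr)\pmod{\tau^{\bar r-1}\fm_V}.
\]
Bring $M$ to diagonal form by row and column operations over $O$, and apply the same operations to the right-hand side. If $q^{d+1}+1$ diagonal entries divided $\tau^{\bar r-1}$, the corresponding minor on the right would be their product times a unit. This contradicts Lemma \ref{lem.Phi}(3) and proves the claim.

Raising all entries to the $q$-th power, we see that $\bigl(\lambda_e(f_ig_j)\bigr)$ has at most $q^{d+1}$ nonzero elementary divisors. So the span of the $f_i$ needs at most $q^{d+1}$ generators, and its length is at most $q^{d+2}\bar r$. As this bound does not depend on the $f_i$, some such span is all of $\cA_e$.
\end{proof}

In the rest of this section, \emph{bounded} means bounded in terms of $d$, $p$ and $e$.

\begin{corollary}\label{cor.Diagonal}
There are a subgroup $H'\subseteq H$ of bounded index and a Gauss extension $O'$ of the admissible $H'$-ring $O$ such that every element of $H'$ acting trivially on $O'$ acts trivially on $\cA_e$. In particular, $B/\fa_e$ is spanned by $H'$-semi-invariants.
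\end{corollary}
\begin{proof}
The group $H$ acts semilinearly on the $\kappa$-vector space $\cA_e/\tau\cA_e$, which has dimension at most $q^{d+1}$. Choose a lattice in this space over an inertial valuation ring of $\kappa$, and let $\Lambda$ be the sum of its $H$-translates. Then $\Lambda$ is finitely generated and torsion free, hence free. Its reduction $W$ modulo the maximal ideal is a $k$-linear representation of $H$ of dimension at most $q^{d+1}$.

Since $|H|$ is prime to $p$, this representation lifts to characteristic zero. By Jordan's theorem, a subgroup $H'$ of bounded index acts on $W$ through an abelian group. Let $O'$ be the Gauss extension associated with the characters of $H'$ in $W$.

If $h\in H'$ acts trivially on $O'$, then it acts linearly on $\Lambda$ and on $\cA_e$, and trivially on $W$. As $h$ has order prime to $p$, its invariants split off from both modules. By Nakayama's lemma, $h$ acts trivially on $\Lambda$, hence on $\cA_e/\tau\cA_e$, hence on $\cA_e$. Finally, $H'$ acts on $O'$ through an abelian quotient, and so it does on $B/\fa_e\subseteq\cA_e$.
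\end{proof}

The following proposition is the first of the two operations described in the introduction.

\begin{proposition}\label{prop.Move}
Let $b\in B$ be $H$-semi-invariant and let $M\geq1$ be an integer. Suppose that $q\geq2N$ and
\[
v_\gamma\bigl(\Phi^e(b^{4N^2M}B)\bigr)\leq\frac r{4N}.
\]
Then there are a subgroup $H''\subseteq H$ of bounded index and an $H''$-jet $\gamma''$ such that $\gamma''(\fa_e)=0$ and $\gamma''(b^M)\neq0$.
\end{proposition}
\begin{proof}
We first find a point of $\cA_e$ without regard to the group. Put $t=q\bar r$ and $s=\lfloor t/(2N)\rfloor$, so that $s\geq1$ and $t<4Ns$. Let $z=\tau^sb^{4NM}$. By hypothesis, $\lambda_e(z^Ng)$ has valuation at most $t/2+t/4$ for some $g\in B$. Hence $z^N\notin\fc_e$. Lemma \ref{lem.BS} gives a valuation ring $V$, with valuation $w$, such that $\fc_eV\subseteq z\fm_V\subseteq\tau^sV$. Since $\tau^t\in\fc_e$, we get
\[
4NM\,w(b)<t\,w(\tau)<4Ns\,w(\tau).
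\]
Thus we have an $O$-algebra map $\cA_e\to V/\tau^sV$ that does not kill $b^M$.

Take $H'$ and $O'$ as in Corollary \ref{cor.Diagonal}. Adjoin one more variable $z_0$ to $O'$, with character chosen so that $z_0b$ is $H'$-invariant. Note that $z_0$ is a unit. Put
\[
O_0=(O')^{H'},\qquad\cA=(\cA_e\otimes_OO')^{H'},\qquad\beta=(z_0b)^M\in\cA.
\]
The action of $H'$ on $\cA_e\otimes_OO'$ factors through the Galois group of $O'/O_0$. By Galois descent, $\cA\otimes_{O_0}O'=\cA_e\otimes_OO'$. In particular, $\cA$ is generated by at most $q^{d+1}$ elements as an $O_0$-module.

Enlarge $V$ so that it dominates $O'$ as well. We obtain an $O_0$-algebra map $\cA\to V/\tau^sV$ that does not kill $\beta$. By Lemma \ref{lem.BoundedDegree}, there is such a map $\cA\to O_1/\tau^s$, where $O_1$ is a complete discrete valuation ring, finite of bounded degree over $O_0$. Tensoring with $O'$ gives an $H'$-equivariant map
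\[
\cA_e\otimes_OO'\to(O_1\otimes_{O_0}O')/\tau^s.
\]

The ring $O_1\otimes_{O_0}O'$ is finite \'etale over $O_1$ and has bounded rank over $O'$. So it is a product of boundedly many complete discrete valuation rings. Let $O''$ be one of them. Its residue field has bounded degree over that of $O'$. Hence an inertial valuation of the latter has boundedly many extensions to the former, and each has residue field $k$. Let $H''\subseteq H'$ be the stabilizer of the factor $O''$ and of one such extension. It has bounded index.

An element of $H''$ acting trivially on the residue field of $O''$ acts trivially on $O'$, and therefore on $O''$. So $O''$ is an admissible $H''$-ring. Let $\gamma''$ be the composite $B\to\cA_e\to O''/\tau^s$. It kills $\fa_e$, which contains a power of $\fn$, so it is an $H''$-jet. It does not kill $b^M$, because $O_1\to O''$ is faithfully flat.
\end{proof}

\section{Lifting jets by Frobenius}

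\begin{definition}\label{def.Frame}
An \emph{$H$-frame of length $m\geq 0$} consists of $H$-semi-invariants $x_1,\dots,x_m\in B$, together with $H$-semi-invariants $g_b\in B$ indexed by $b\in\{0,\dots,p-1\}^m$. Its \emph{determinant} is
\[
\Delta=\det\bigl(\Phi(x^ag_b)\bigr)_{a,b},\qquad a,b\in\{0,\dots,p-1\}^m.
\]
For $f\in B$, let $c_a(f)$ be the determinant obtained by replacing row $a$ with $\bigl(\Phi(fg_b)\bigr)_b$. Put
\[
\err(f)=\Delta^pf-\sum_ac_a(f)^px^a.
\]
The \emph{error ideal} $E\subseteq B$ of the frame is generated by the elements $\Delta\err(f)$ with $f\in B$.
\end{definition}

Each $c_a$ is $p^{-1}$-linear and satisfies $c_a(f)\in\Phi(fB)$. Moreover, $c_a(x^a)=\Delta$, and $c_a(x^{a'})=0$ for the other indices $a'$. It follows that $\err$ is linear over $p$-th powers and vanishes on all monomials in $x$. So $E$ measures the failure of $x_1,\dots,x_m$ to be a $p$-basis.

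If $f$ is semi-invariant with character $\chi$, then $\Phi(f)$ is semi-invariant with character $\chi^{1/p}$. Hence $\Delta$ is semi-invariant, say with character $\eta$. If $\chi^a$ denotes the character of $x^a$, then
\begin{equation}\label{eq.ca}
h\bigl(c_a(f)\bigr)=\eta(h)\,\chi^a(h)^{-1/p}\,c_a(hf)\qquad(h\in H).
\end{equation}

The second operation is the following form of Hensel's lemma. It changes neither the group nor the ring $O$.

\begin{proposition}\label{prop.Hensel}
Fix an $H$-frame. Let $\gamma\colon B\to O/\tau^r$ be an $H$-jet such that
\[
\gamma\bigl(\Phi(E)\bigr)=0\qquad\text{and}\qquad\delta:=v_\gamma(\Delta)<\frac r{4(p+2)}.
\]
Let $\xi_i\in O$ be a lift of $\gamma(x_i)$ that is semi-invariant with the same character as $x_i$. Then there is an $H$-jet $\gamma^+\colon B\to O/\tau^{r^+}$, of precision $r^+=p\bigl(r-(p+2)\delta\bigr)\geq\frac32r$, such that
\begin{enumerate}
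\item $\gamma^+\equiv\gamma\pmod{\tau^{r-(p+1)\delta}}$, and in particular $v_{\gamma^+}(\Delta)=\delta$;
\item $\gamma^+(x_i)=\xi_i$ for all $i$;
\item if $I\subseteq B$ is an ideal with $\gamma^+(I)\neq0$, then $v_\gamma(\Phi(I))<r-(p+1)\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define a $k$-linear map
\[
\sigma\colon B\to O/\tau^{pr},\qquad\sigma(f)=\sum_a\gamma\bigl(c_a(f)\bigr)^p\xi^a.
\]
Let $u\in O$ be the $p$-th power of a semi-invariant lift of $\gamma(\Delta)$. It has valuation $p\delta$. We have
\begin{equation}\label{eq.sigma}
\sigma(f^pg)=\gamma(f)^p\sigma(g),\qquad\sigma(x^a)=u\xi^a,\qquad\sigma(E)=0.
\end{equation}
The second identity is clear when all exponents are less than $p$. It then follows for every $a\in\mathbb N^m$ from the first, because $\gamma(x_i)^p=\xi_i^p$ in $O/\tau^{pr}$. The third holds because $c_a(E)\subseteq\Phi(E)$.

Since $E\subseteq\Phi(E)$, we have $\gamma(\Delta\err(f))=0$, and so $v_\gamma(\err(f))\geq r-\delta$. This says that
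\[
\sigma(f)\equiv u\,\gamma(f)\pmod{\tau^{r-\delta}}.
\]
Therefore $\sigma(f)$ is divisible by $u$. The quotient $\psi(f)=\sigma(f)/u$ is well defined in $O/\tau^{p(r-\delta)}$, and it is congruent to $\gamma(f)$ modulo $\tau^{r-(p+1)\delta}$. By \eqref{eq.sigma}, $\psi(1)=1$ and $\psi(x_i)=\xi_i$. By \eqref{eq.ca}, $h\sigma(f)=\eta(h)^p\sigma(hf)$, while $hu=\eta(h)^pu$. So $\psi$ is equivariant.

For $f,g\in B$, the definition of $\err$ gives
\[
\Delta^{3p}fg\equiv\Delta^p\sum_{a,b}\bigl(c_a(f)c_b(g)\bigr)^px^{a+b}\pmod E.
\]
Applying $\sigma$ and using \eqref{eq.sigma}, we get $u^3\sigma(fg)=u^2\sigma(f)\sigma(g)$. Hence $\psi$ is multiplicative modulo $\tau^{p(r-4\delta)}$. As $p+2\geq4$, the reduction $\gamma^+$ of $\psi$ modulo $\tau^{r^+}$ is an $H$-jet, and it satisfies (1) and (2).

For (3), suppose that $v_\gamma(\Phi(I))\geq r-(p+1)\delta$. Then $\sigma(I)$ is divisible by $\tau^{p(r-(p+1)\delta)}$. Dividing by $u$ shows that $\gamma^+(I)=0$.
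\end{proof}

\section{Existence of an inertial valuation}

\begin{theorem}\label{thm.Core}
There is a number $J_0(d,p)$ such that, in Setting \ref{set.Main}, some subgroup of $G$ of index at most $J_0(d,p)$ has an inertial valuation on $K$ whose valuation ring dominates $S$.
\end{theorem}

The proof occupies this section. Suppose that the theorem fails for some $d$ and $p$. Then for every $\nu\in\mathbb N$ there is a triple $(k_\nu,S_\nu,G_\nu)$ as in Setting \ref{set.Main} in which no subgroup of index at most $\nu$ has such a valuation.

Fix a nonprincipal ultrafilter on $\mathbb N$. We suppress $\nu$ from the notation, and every assertion is meant to hold for almost all $\nu$. A \emph{constant} is a number independent of $\nu$. Let $\bB$ be the ultraproduct of the rings $B$. It carries the map $\Phi$, and a sequence of ideals of the rings $B$ defines an ideal of $\bB$, which we denote by the same letter. One such ideal is contained in another exactly when the containment holds for almost all $\nu$.

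\begin{definition}
A \emph{family of jets} is a sequence $\gamma$ of $H$-jets, where $[G:H]$ is bounded by a constant. The precision $r$ may vary with $\nu$. The family is \emph{contracting} if for every constant $\varepsilon>0$ there is a constant $e$ such that
\[
v_\gamma\bigl(\Phi^e(fB)\bigr)\leq\varepsilon r\quad\text{for every $f\in B$ with $\gamma(f)\neq0$.}
\]
We put
\[
\fp(\gamma)=\bigl\{f\in\bB\bigm|\gamma\bigl(\Phi^e(fB)\bigr)=0\text{ for every constant }e\geq0\bigr\}.
\]
A \emph{frame for $\gamma$} is a sequence of $H$-frames of constant length whose determinant $\Delta$ does not lie in $\fp(\gamma)$.
\end{definition}

The ideal $\fp(\gamma)$ is $\Phi$-stable. It is radical, since $f\in\Phi(f^p\bB)$. Suppose that $\gamma$ is contracting and $f\notin\fp(\gamma)$. The ideals $\Phi^e(fB)$ increase with $e$, and one of them is not killed by $\gamma$. Hence for every constant $\varepsilon>0$,
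\begin{equation}\label{eq.Visible}
v_\gamma\bigl(\Phi^e(fB)\bigr)\leq\varepsilon r\quad\text{for all sufficiently large constants $e$.}
\end{equation}
Taking $\varepsilon<1/N$, we see that a contracting family satisfies
\begin{equation}\label{eq.Intersection}
\fp(\gamma)=\bigcap_{e\text{ constant}}\fa_e(\gamma).
\end{equation}
Replacing $H$ by a subgroup of index bounded by a constant changes neither these ideals nor the property of being contracting.

\begin{lemma}\label{lem.Start}
There is a contracting family of jets with a frame of length $0$. Every frame for a family of jets has length at most $d+1$.
\end{lemma}
\begin{proof}
Since $B_0=S$ is local, the homogeneous nonunits of $B$ generate a proper $G$-stable graded ideal. The quotient is either $k$ or $k[t^{\pm1}]$ with $t$ homogeneous, and then $t$ is semi-invariant. Let $\kappa$ be its fraction field. The trivial valuation, or the $t$-adic one, is inertial for $G$. So $\kappa[[\tau]]$ is an admissible $G$-ring, and $B\to\kappa$ is a $G$-jet of precision $1$. These jets form a contracting family, with $e=0$ for every $\varepsilon$.

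The element $g$ of Lemma \ref{lem.Phi}(2) is a frame of length $0$ with $\Delta=1$. The last assertion follows from Lemma \ref{lem.Phi}(3), since $\Delta$ is a nonzero determinant of size $p^m$.
\end{proof}

From now on, $m$ is the largest length of a frame for any contracting family of jets.

\begin{lemma}\label{lem.Maximal}
Let $\gamma$ be a contracting family of jets with a frame of length $m$. Then the error ideal $E$ of this frame is contained in $\fp(\gamma)$.
\end{lemma}
\begin{proof}
Suppose not. By \eqref{eq.Intersection}, there are a constant $e$ and an element $f\in\bB$ with $\Delta\err(f)\notin\fa_e$. The map $\err$ is additive, and it sends $\fa_{e+1}$ into $\fa_e$ by \eqref{eq.ae}. By Corollary \ref{cor.Diagonal}, after shrinking $H$ the quotient $B/\fa_{e+1}$ is spanned by semi-invariants. So we may assume that $f$ is semi-invariant.

Since $\fp(\gamma)$ is radical, there is a prime $\fq$ of $\bB$, minimal over $\fp(\gamma)$, that does not contain $\Delta\err(f)$. This prime is $\Phi$-stable. Indeed, if $a\in\fq$, then $sa\in\fp(\gamma)$ for some $s\notin\fq$, and so $s\Phi(a)=\Phi(s^pa)\in\fp(\gamma)$. Thus $\Phi$ induces a $p^{-1}$-linear map on the field $L=K(\bB/\fq)$, which is nonzero by Lemma \ref{lem.Phi}(2).

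As $\Delta\neq0$ in $L$, the monomials $x^a$ with exponents less than $p$ are linearly independent over $L^p$. The $L^p$-linear map $\err$ kills $L^p(x_1,\dots,x_m)$ but not $f$. Hence the $p^{m+1}$ monomials $x^af^j$ with exponents less than $p$ are linearly independent over $L^p$. Because $\Phi\neq0$ on $L$, the functions
\[
\bB\to L,\qquad g\mapsto\Phi(x^af^jg)
\]
are then linearly independent over $L$. So there are $p^{m+1}$ elements $g'_b\in\bB$ such that
\[
\Delta'=\det\bigl(\Phi(x^af^jg'_b)\bigr)\notin\fq.
\]

By \eqref{eq.Intersection}, $\Delta'\notin\fa_{e'}$ for some constant $e'$. The determinant is additive in each $g'_b$, and it lies in $\fa_{e'}$ as soon as one $g'_b$ lies in $\fa_{e'+1}$. Shrinking $H$ again by Corollary \ref{cor.Diagonal}, we may replace the $g_b'$ one at a time by semi-invariants, keeping $\Delta'\notin\fa_{e'}$. This gives a frame of length $m+1$ for a contracting family, contrary to the choice of $m$.
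\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.Core}]
Choose a contracting family $\gamma$ with a frame of length $m$. We use the notation of Definition \ref{def.Frame} for this frame.

We first move to a jet along which $\Delta$ has small valuation. Put $M=4(p+2)$. No power of $\Delta$ lies in $\fp(\gamma)$. By \eqref{eq.Visible}, Proposition \ref{prop.Move} applies to $b=\Delta$ for some constant $e_0$. After shrinking $H$, we obtain a family of $H$-jets $\gamma_0$, of precision $r_0$, with
\[
\gamma_0\bigl(\fa_{e_0}(\gamma)\bigr)=0\qquad\text{and}\qquad\delta:=v_{\gamma_0}(\Delta)<\frac{r_0}{4(p+2)}.
\]
By Lemma \ref{lem.Maximal}, $E\subseteq\fa_{e_0+j}(\gamma)$ for every constant $j$. So \eqref{eq.ae} gives
\begin{equation}\label{eq.Deep}
\gamma_0\bigl(\Phi^j(E)\bigr)=0\quad\text{for every constant }j.
\end{equation}

Choose semi-invariant lifts $\tilde x_i$ of the $\gamma_0(x_i)$. Replace the target ring of $\gamma_0$ by its Gauss extension $O$ in new variables $z_1,\dots,z_m$, where $z_i$ has the character of $x_i$. Put
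\[
\xi_i=\tilde x_i+\tau^{r_0}z_i.
\]
The derivations $\partial/\partial z_i$ extend to $O$, and $\partial\xi_j/\partial z_i$ is $\tau^{r_0}$ if $i=j$ and zero otherwise. Hence the monomials $\xi^a$ with exponents less than $p$ are linearly independent over $K(O)^p$.

For each $\nu$, apply Proposition \ref{prop.Hensel} repeatedly, always with these $\xi_i$. It defines $\gamma_{j+1}=\gamma_j^+$, of precision $r_{j+1}\geq\frac32r_j$, for as long as $\gamma_j(\Phi(E))=0$.

\smallskip
\noindent\emph{Claim. For almost all $\nu$, the process never stops.}

Otherwise, for almost all $\nu$ there is a first index $n=n(\nu)$ with $\gamma_n(\Phi(E))\neq0$. Proposition \ref{prop.Hensel}(3) then gives $\gamma_0(\Phi^{n+1}(E))\neq0$. By \eqref{eq.Deep}, $n$ exceeds every constant.

Let $e\geq 1$ be a constant and suppose that $\gamma_n(f)\neq0$. Using Proposition \ref{prop.Hensel}(3) $e$ times, we find
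\[
v_{\gamma_{n-e}}\bigl(\Phi^e(fB)\bigr)<r_{n-e}-(p+1)\delta.
\]
By Proposition \ref{prop.Hensel}(1), $\gamma_n$ and $\gamma_{n-e}$ agree modulo $\tau^{r_{n-e}-(p+1)\delta}$. Therefore
\[
v_{\gamma_n}\bigl(\Phi^e(fB)\bigr)<r_{n-e}\leq(2/3)^er_n.
\]
So the jets $\gamma_n$ form a contracting family. Since $\gamma_n(\Delta)\neq0$, our frame of length $m$ is also a frame for this family. By Lemma \ref{lem.Maximal}, $E\subseteq\fp(\gamma_n)$, and hence $\gamma_n(\Phi(E))=0$. This contradiction proves the claim.
\smallskip

Fix a $\nu$ for which the process never stops. By Proposition \ref{prop.Hensel}(1) and (2), the $\gamma_j$ converge to an $H$-equivariant $k$-algebra map
\[
\gamma_\infty\colon B\to O
\]
with $\gamma_\infty(\Phi(E))=0$, $\gamma_\infty(\Delta)\neq0$ and $\gamma_\infty(x_i)=\xi_i$.

We show that its kernel $P$, a prime ideal, is zero. Let $f\in P$. Since $E\subseteq P$ and $\Delta\notin P$, we have $\err(f)\in P$, that is,
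\[
\sum_a\gamma_\infty\bigl(c_a(f)\bigr)^p\xi^a=0.
\]
By the independence of the $\xi^a$, every $c_a(f)$ lies in $P$. Now
\[
\Delta^2\Phi(f)-\Delta\sum_ac_a(f)\Phi(x^a)=\Phi\bigl(\Delta^p\err(f)\bigr)\in\Phi(E)\subseteq P,
\]
so $\Phi(f)\in P$. Thus $\Phi(P)\subseteq P$, and $P=0$ by Lemma \ref{lem.Phi}(1).

We have embedded $K$ equivariantly in $K(O)$. Compose the $\tau$-adic valuation with an inertial valuation of the residue field of $O$, and restrict to $K$. The result is inertial for $H$. Its valuation ring dominates $S=k+\fn$, because $\gamma_\infty(\fn)\subseteq\tau O$. This holds for almost all $\nu$, and $[G:H]$ is bounded by a constant. That contradicts the choice of the triples $(k_\nu,S_\nu,G_\nu)$.
\end{proof}

\section{The Jordan property for fundamental groups}\label{sec.Main}

Put $J(d,p)=J_0(d,p)!$ for $d\geq1$, and $J(0,p)=1$. Recall that the \emph{inertia group} of a valuation ring consists of the automorphisms that preserve it and act trivially on its residue field.

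\begin{theorem}\label{thm.Inertia}
Let $S$ be a strongly $F$-regular local ring of dimension $d$. Let $G$ be a finite group of automorphisms of $S$, of order prime to $p$, acting trivially on the residue field. Then $G$ has a normal subgroup $A$ of index at most $J(d,p)$ which lies in the inertia group of a valuation ring of $K(S)$ dominating $S$. The group $A$ is abelian and generated by at most $d$ elements.
\end{theorem}
\begin{proof}
We may assume that $d\geq1$. The ring $\widehat S^G$ is complete and local, and by averaging it has the same residue field as $S$. Let $k_0$ be a coefficient field of $\widehat S^G$ and let $k$ be an algebraic closure of $k_0$. The ring $S'=\widehat S\,\widehat\otimes_{k_0}k$ is $F$-finite and flat over $S$, with closed fiber $k$. So $S'$ is strongly $F$-regular of dimension $d$, and $(k,S',G)$ is as in Setting \ref{set.Main}.

Let $A$ be the intersection of the conjugates of the subgroup given by Theorem \ref{thm.Core}. By Abhyankar's inequality, a valuation of $K(S')$ dominating $S'$ has rational rank at most $d$. Lemma \ref{lem.TameInertia} shows that $A$ is abelian with at most $d$ generators. It remains to restrict the valuation to $K(S)$.
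\end{proof}

\begin{theorem}\label{thm.Jordan}
Let $R$ be a strictly Henselian strongly $F$-regular local ring of dimension $d\geq2$, and let $Z\subseteq\Spec R$ be closed of codimension at least $2$. Then $\fg(\Spec R\setminus Z)$ has a normal abelian subgroup of index at most $J(d,p)$ which is generated by at most $d$ elements.
\end{theorem}
\begin{proof}
By \cite[Theorem 5.1]{CRST18} and its proof, this group is finite of order prime to $p$. It is the Galois group of a finite local extension $R\subseteq S$ of normal domains that is \'etale in codimension one and trivial on residue fields. The ring $S$ is strongly $F$-regular by \cite[Theorem 3.1]{CRST18}. Apply Theorem \ref{thm.Inertia}.
\end{proof}

\begin{corollary}
Let $R$ be as in Theorem \ref{thm.Jordan}, let $U$ be the regular locus of $\Spec R$, and put $J=J(d,p)$.
\begin{enumerate}
\item The group $\fg(U)$ is generated by at most $d+\log_2J$ elements, and its irreducible complex representations have dimension at most $J$.
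\item For fixed $d$ and $p$, only finitely many nonabelian simple groups occur as subquotients of the groups $\fg(U)$.
\item For each prime $\ell>J$ other than $p$, the $\ell$-torsion subgroup $\Cl(R)[\ell]$ has dimension at most $d$ over $\mathbb F_\ell$.
\end{enumerate}
\end{corollary}
\begin{proof}
Parts (1) and (2) hold for any finite group with a subgroup as in Theorem \ref{thm.Jordan}. For (3), units of $R$ are $\ell$-th powers, so Kummer theory identifies $\Cl(R)[\ell]$ with $\Hom(\fg(U),\mu_\ell)$. When $\ell>J$, such a character is determined by its restriction to the abelian subgroup.
\end{proof}

The next consequence uses the valuation itself.

\begin{corollary}\label{cor.Models}
Let $R$ be as in Theorem \ref{thm.Jordan}, and let $Y\to\Spec R$ be a proper birational morphism from a normal integral scheme. Then $\fg(Y)$ has order at most $J(d,p)$.
\end{corollary}
\begin{proof}
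Let $Y'\to Y$ be a connected finite \'etale Galois cover with group $G$, and let $S$ be the normalization of $R$ in $K(Y')$. Since $Y\to\Spec R$ is an isomorphism outside a subset of $\Spec R$ of codimension at least $2$, the extension $R\subseteq S$ is \'etale in codimension one. As in the proof of Theorem \ref{thm.Jordan}, Theorem \ref{thm.Inertia} applies to $S$ and $G$.

The resulting valuation has a center on $Y'$. The subgroup $A$ fixes this point and acts trivially on its residue field. Since $Y'\to Y$ is a $G$-torsor, $A$ is trivial. Hence $|G|\leq J(d,p)$.
\end{proof}

We now allow ramification along a reduced divisor $D$ on $\Spec R$. Let $\pi_1^{\mathrm t}(R,D)$ be the Galois group of the maximal extension of $K(R)$ that is tamely ramified at the generic points of $D$ and unramified at all other points of codimension one. The pair $(R,D)$ is \emph{$F$-pure} if the map $R\to F_*R((p-1)D)$ splits.

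\begin{theorem}\label{thm.Abhyankar}
Let $(R,\fm)$ be a Henselian strongly $F$-regular local ring of dimension $d$ with algebraically closed residue field. Let $D$ be a reduced divisor such that $(R,D)$ is $F$-pure. Then $\pi_1^{\mathrm t}(R,D)$ has order prime to $p$, and it has an open normal abelian subgroup of index at most $J(d,p)$, topologically generated by at most $d$ elements.
\end{theorem}
\begin{proof}
We first recall why $(R,tD)$ is strongly $F$-regular for rational $0\leq t<1$; compare \cite{HW02}. Choose $q$ with $t\leq1-1/q$. Iterating the given splitting shows that $R\to F^e_*R((q-1)D)$ splits. Given $c\neq0$, choose a splitting of $R\to F^{e'}_*R(\Div c)$, twist it by $(q-1)D$, and compose the two. We find that
\[
R\to F_*^{e+e'}R\bigl(\Div c+p^{e'}(q-1)D\bigr)
\]
splits. Since $p^{e'}(q-1)\geq\lceil t(p^{e+e'}-1)\rceil$, this is what was needed.

Let $G$ be a finite quotient of $\pi_1^{\mathrm t}(R,D)$, and let $\pi\colon\Spec S\to\Spec R$ be the corresponding normal cover. The ring $(S,\fn)$ is local, with the same residue field as $R$. By tameness, $\Theta=\pi^*(tD)-\Ram$ is effective for $t=1-1/|G|$. The transformation rule \cite[Theorem 4.4]{CRST18} says that
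\[
f\cdot s(S,\Theta)=|G|\cdot s(R,tD),
\]
where the integer $f$ is zero unless $\Tr\colon S\to R$ is surjective. The right-hand side is positive. So $S$ is strongly $F$-regular and $\Tr$ is surjective. Since $S=R+\fn$ and $\Tr(\fn)\subseteq\fm$, it follows that $\Tr(1)=|G|$ is a unit.

By Theorem \ref{thm.Inertia}, $G$ has a normal abelian subgroup of index at most $J(d,p)$ with at most $d$ generators. As $G$ varies, the sets of such subgroups form an inverse system of nonempty finite sets. An element of its limit gives the required open subgroup.
\end{proof}

\begin{example}
The diagonal action of $\mu_\ell^d$ on $k[[x_1,\dots,x_d]]$, for large primes $\ell$, shows that the number $d$ of generators in Theorem \ref{thm.Inertia} cannot be lowered. The groups $\GL_2(\mathbb F_q)$ acting on $k[[x,y]]$ show that the order must be prime to $p$.

Strong $F$-regularity cannot be weakened to $F$-purity. For a prime $\ell\neq p$ with $\ell\geq3$, the cone over an ordinary elliptic normal curve of degree $\ell$ is $F$-pure. It carries a faithful action of the Heisenberg group of order $\ell^3$, whose abelian subgroups have index at least $\ell$.
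\end{example}

The prime $p$ enters our constant through the rank $q^{d+1}$ in Proposition \ref{prop.Rank}, and through the ultraproduct, in which $p$ is fixed. The theorem of \cite{BFMS22} suggests that this dependence is an artifact of the proof.

\begin{question}
Can $J(d,p)$ be chosen independently of $p$?
\end{question}

Likewise, we know no example in which the group in Corollary \ref{cor.Models} is nontrivial.

\begin{question}
Is every normal proper birational model of a strictly Henselian strongly $F$-regular singularity simply connected?
\end{question}

\end{document}
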